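\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\T{{\mathcal T}}
\def\R{{\mathbb R}}
\DeclareMathOperator*{\Av}{Av}

\begin{document}

\title[When shape is a measurable invariant]{When shape is a measurable
invariant: joinings of deformed substitution tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the measure-theoretic dynamics of shape deformations of
substitution tilings of $\R^d$. Suppose that the substitution acts
hyperbolically on $H^1$ and expands some class that does not come from a
linear map. For almost every shape, each ergodic self-joining of the
translation action is either the product measure or boundedly
finite-to-one. Under a further condition, automatic in dimension one and
for non-Pisot stretching factors, there are only finitely many such
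joinings up to translation. The measurable dynamics then remember the
shape. A nearby shape gives a measurably isomorphic system only if it
gives a topologically conjugate one, and an isomorphism with another
hyperbolic deformed substitution tiling forces a rational map on
cohomology that matches the shapes and intertwines powers of the
substitutions.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Take a substitution tiling and alter the edge vectors of its tiles,
keeping the record of which tiles touch. The old and new tiling spaces
are homeomorphic \cite{SW}, but translations act on them differently.
Clark and Sadun \cite{CS} encoded the shape by a class in
$H^1(\T,\R^d)$. They proved that nearby shapes give topologically
conjugate actions exactly when their classes differ by an
\emph{asymptotically negligible} class, that is, one contracted by the
substitution. They also found when a generic shape is topologically
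weakly mixing. Now, each deformed system has a unique invariant
probability measure. How much of the shape survives if only the
measure-preserving action is kept? What symmetries, factors and joinings
does a typical shape have?

Throughout, $\T$ is the tiling space of a primitive, nonperiodic
substitution $\sigma$ of $\R^d$ that expands by a scalar $\lambda>1$ and
has finite local complexity with respect to translations. We fix a
finite-dimensional $\sigma^*$-invariant subspace $V\subset H^1(\T,\R)$
that is spanned by integral classes and contains the classes of the
constant 1-forms. The main case is $V=H^1(\T,\R)$ \cite{AP}. A
\emph{shape} is an element $f\in V\otimes\R^d$. It is \emph{admissible}
if its average, a $d\times d$ matrix, is invertible, and then it defines
a deformed system $\T_f$ with action $T_t$ and invariant measure $\mu_f$.
``Almost every shape'' refers to Lebesgue measure on the open set of
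admissible shapes.

We call $V$ \emph{hyperbolic} if $\sigma^*$ has no eigenvalue of modulus
one on $V$. We call it \emph{flexible} if, in addition, more than $d$
eigenvalues, counted with multiplicity, have modulus greater than one.
If $V$ is hyperbolic but not flexible, then all shapes are conjugate up
to linear maps \cite[Corollary 1.6]{CS}, so there is nothing to compare.

Earlier work on these questions falls into three groups. For almost
every shape, weak mixing with polynomial rates was proved by Bufetov and
Solomyak \cite{BS2} in one dimension, and by Trevi\~no \cite{Tr} and
Solomyak and Trevi\~no \cite{ST} in higher dimensions. Measurable
isomorphisms are understood for substitutions of constant length
\cite{HP} and constant shape \cite{Ca}, by arguments that use an odometer
factor; a weakly mixing deformation has none. Minimal self-joinings are
known for Chacon's map \cite{JRS}, and Son \cite{Son} proved them for
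particular two-letter tilings with an irrational ratio of lengths. Those
proofs use nearby orbits that separate and then run together again after
a bounded delay. We shall not need such orbits.

Represent the classes in $V$ by pattern-equivariant 1-forms \cite{KP}.
Two tilings are \emph{parallel} if, for each of these forms, the
integrals from $0$ to $s$ in the two tilings differ by a bounded function
of $s\in\R^d$. In other words, no deformation pulls them apart. The
relation does not involve a choice of shape, and is akin to the global
shadowing of Barge and Gambaudo \cite{BG}. In Section 4 we show that it
accounts for all self-joinings.

\begin{thm}\label{A}
Let $V$ be flexible. For almost every shape $f$, the system $\T_f$ is
weakly mixing, and there is a number $N$ with the following property.
The support of any ergodic self-joining other than $\mu_f\times\mu_f$
consists of parallel pairs, and it projects at most $N$-to-one to each
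factor.
\end{thm}

In particular, if parallel tilings are always translates of one another,
then almost every shape has two-fold minimal self-joinings.

A vector $e\neq0$ is a \emph{straight direction} if the integral of each
form along segments parallel to $e$ differs from a linear function of
the length by a uniformly bounded amount. A flexible $V$ has no straight
direction if $d=1$, or if $\lambda$ is not a Pisot number (Lemma
\ref{auto}; we count integers as Pisot).

\begin{thm}\label{B}
Let $V$ be flexible, with no straight direction. For almost every shape
$f$:
\begin{enumerate}
\item Up to applying $\mathrm{id}\times T_t$, the system $\T_f$ has
finitely many ergodic self-joinings.
\item The translations have finite index in the measurable centralizer
of $\T_f$.
\item An ergodic joining of $\T_f$ with any ergodic $\R^d$-action $Y$ is
either the product or a finite extension of $Y$. In particular, $\T_f$
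is a finite extension of each of its nontrivial factors.
\end{enumerate}
\end{thm}

In Section 5 we compare a typical shape with an \emph{arbitrary} one.

\begin{thm}\label{C}
Let $V$ be flexible, with no straight direction. Almost every shape $f$
has the following two properties.
\begin{enumerate}
\item Let $(\T',\sigma',\lambda')$ be any substitution tiling space of
$\R^d$ as above, let $V'$ be hyperbolic, and let $g\in V'\otimes\R^d$ be
admissible. If $\T_f$ is a measurable factor of $\T'_g$, then there are
a rational linear map $A^*:V\to V'$ and integers $a,b\ge1$ such that
\[
A^*(\sigma^*)^a=(\sigma'^*)^bA^*,\qquad \lambda^a=\lambda'^{\,b},
\]
and $g-A^*f$ is asymptotically negligible.
\item For all $g$ in some neighborhood of $f$ in $V\otimes\R^d$, the
systems $\T_f$ and $\T_g$ are measurably isomorphic if and only if they
are topologically conjugate, if and only if $g-f$ is asymptotically
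negligible.
\end{enumerate}
\end{thm}

Part (2) carries the local classification \cite[Theorem 1.5]{CS} into
the measurable category. Part (1) contains a measurable form of the
Cobham theorem of Cortez and Durand \cite{CD}. The model for all three
theorems is Ratner's work on horocycle flows and their time changes
\cite{R1,R2}.

Here is the mechanism. Let $(x,y)$ be typical for a joining, and
translate both tilings by a vector along which a large patch of $x$
repeats. The tiling $y$ is replaced by a new partner $y'$ for the same
patch. Unless $y$ and $y'$ fit together cohomologically, a tiny change of
shape slides one past the other by a long distance. We show in Section 3
that, for almost every shape, this makes $y$ and $y'$ independent. But
$x$ cannot be correlated with many pairwise independent partners. So the
fit is exact at all large scales, and $x$ is parallel to $y$. The idea of
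averaging over a parameter along a sparse sequence of return times
appears in Chaika's work \cite{Ch}, and that of bounding joinings by
counting partners in King's \cite{Ki}.

Section 2 sets up the notation. Section 6 gives examples, including
tilings with minimal self-joinings in every dimension, and says what is
left open.

\section{The Cocycle $H$}

We recall some standard facts \cite{So1,So2}. The space $\T$ is compact,
minimal and uniquely ergodic, with invariant measure $\mu$. The map
$\sigma$ is a homeomorphism that preserves $\mu$, and
$\sigma(x-s)=\sigma x-\lambda s$. Let $B_R$ be the ball of radius $R$
about the origin. Two tilings \emph{agree on $B_R$} if they have the same
tiles meeting $B_R$; their images under $\sigma$ then agree on
$B_{\lambda R}$. Two tilings are close when they agree on a large ball
after a small translation. Finally, $\T$ is \emph{linearly repetitive}:
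there is an $L$ such that, for all $x,w\in\T$ and $R\ge1$, some $x-u$
with $|u|\le LR$ agrees with $w$ on $B_R$.

A continuous function on $\T$ is \emph{local}, of radius $R$, if it takes
equal values on tilings that agree on $B_R$. Local functions are dense in
$C(\T)$. We write $\Av$ for an average with respect to Lebesgue measure,
and $C,c$ for positive constants that may change from line to line.

Assume $V$ is hyperbolic. Let $E=V^*$, and let $M:E\to E$ be the
transpose of $\sigma^*$. Write $E=E^+\oplus E^-$ and $v=v^++v^-$ for the
splitting into expanding and contracting parts. Fix $\theta>1$ smaller
than the modulus of every eigenvalue on $E^+$. Choose closed
pattern-equivariant forms $\omega_\alpha$ representing the classes
$\alpha\in V$, linearly in $\alpha$. Define $\gamma_x(s)\in E$ by
$\alpha(\gamma_x(s))=\int_0^s\omega_\alpha$, the integral being taken in
the tiling $x$. Then $\gamma_x(s+s')=\gamma_x(s)+\gamma_{x-s}(s')$, and
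there is a local function $b$ with
\begin{equation}\label{cob}
\gamma_{\sigma x}(\lambda s)=M\gamma_x(s)+b(x-s)-b(x).
\end{equation}

A shape is a linear map $f:E\to\R^d$. It is asymptotically negligible
exactly when it vanishes on $E^+$ \cite[Theorem 3.1]{CS}. The undeformed
shape $f_0$ satisfies $f_0M=\lambda f_0$, and
$f_0\gamma_x(s)=s+b_0(x-s)-b_0(x)$ with $b_0$ local. Put
$\iota(s)=\int\gamma_x(s)\,d\mu(x)$. Then $\iota$ is linear,
$M\iota=\lambda\iota$ and $f_0\iota=\mathrm{id}$. A shape $f$ is
admissible when $f\iota$ is invertible.

It suffices to prove our theorems for almost every $f$ in a closed ball
$U$ of admissible shapes, which we now fix. Convolving the forms with a
wide bump function does not change their classes, and by unique
ergodicity it makes the derivative of $\gamma_x$ uniformly close to
$\iota$. So we may assume that the maps
\[
F_x=f\circ\gamma_x:\R^d\to\R^d\qquad(x\in\T,\ f\in U)
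\]
are uniformly bi-Lipschitz diffeomorphisms. The system $\T_f$ is the
space $\T$ with the action $T_t=T^f_t$ given by $T_{F_x(s)}x=x-s$. Up to
topological conjugacy this is the deformed tiling space of \cite{CS}; see
\cite{JS}. It is uniquely ergodic, and $\mu_f$ is equivalent to $\mu$.

Fix $R_0\ge1$ larger than the radii of the forms and of $b$ and $b_0$.
For $R\ge R_0$, a vector $u$ is a \emph{return of $x$ of size $R$} if $x$
and $x-u$ agree on $B_R$. Its \emph{class} is $v=\gamma_x(u)$, and
$f_0v=u$. We take $R_0$ so large that a fixed integral basis of $V$ has
integer values on all such classes. A return of $x$ of size $R+|s|$ is a
return of $x-s$ of size $R$, with the same class. By \eqref{cob},
$\lambda^nu$ is a return of $\sigma^nx$ with class $M^nv$. The return
classes therefore generate a discrete group $\Lambda$ with
$M\Lambda\subset\Lambda$. It spans $E$, since a class that vanishes on
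all large returns is zero \cite[Theorem 2.3]{CS}.

The next lemma straightens $\gamma$ so that it is exactly self-similar.
Limit objects of this kind go back at least to \cite{BS1,BG}.

\begin{lem}\label{H}
There is a continuous cocycle $H_x(s)\in E^+$, depending only on the
tiles of $x$ within $R_0$ of the segment $[0,s]$, such that
\[
H_{\sigma x}(\lambda s)=MH_x(s),\qquad f_0H_x(s)=s,\qquad
|H_x(s)-\gamma_x(s)|\le C .
\]
If $u$ is a return of $x$ with class $v$, then $H_x(u)=v^+$ and
$|v^-|\le C$.
\end{lem}

\begin{proof}
The function $h=\sum_{n\ge0}M^{-n-1}b^+\circ\sigma^n$ is local of radius
$R_0$, and $Mh=b^++h\circ\sigma$. Put
$H_x(s)=\gamma_x(s)^++h(x-s)-h(x)$. The scaling relation follows from
\eqref{cob}, and $H_x(u)=v^+$ follows from locality. Iterating
\eqref{cob} with $\sigma^{-1}$ shows that $\gamma_x(s)^-$ is bounded.
Finally, $f_0H_x(s)-s$ is bounded and is multiplied by $\lambda$ under
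substitution, so it vanishes.
\end{proof}

Thus $x$ and $y$ are parallel exactly when $H_x-H_y$ is bounded. For
$v\in\Lambda$ define the \emph{defect}
\[
\Delta_v(y)=H_y(f_0v)-v^+ .
\]
It is a local function, and
$\Delta_{M^nv}(y)=M^n\Delta_v(\sigma^{-n}y)$. It measures how far $y$ is
from behaving like a tiling with a return of class $v$. A defect that is
nonzero somewhere is of definite size nearby:

\begin{lem}\label{gap}
Given $v\in\Lambda$ and $r>0$ there is a $c>0$ such that, whenever
$\Delta_v(y)\ne0$, we have $|\Delta_v(y-s)|\ge c$ for all $s$ in some
ball of radius $c$ contained in $B_r$.
\end{lem}

\begin{proof}
Let $y$ be a limit of tilings with nonzero defect. These agree with small
translates of $y$ on large balls, so $\Delta_v(y-s)\ne0$ for arbitrarily
small $s$. The continuous function $\max_{|s|\le r/2}|\Delta_v(y-s)|$ is
therefore positive on the compact set $\overline{\{\Delta_v\ne0\}}$. Now
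use the uniform continuity of $\Delta_v$.
\end{proof}

\section{Typical Shapes}

From now on $V$ is flexible. Fix an even real Schwartz function $\chi$ on
$\R^d$ whose Fourier transform equals $1$ on $B_1$ and is supported in
$B_2$. For integers $q\ge2$ put $k_q(t)=q^d\chi(qt)-q^{-d}\chi(t/q)$.
Then $\hat k_q$ is supported in the annulus $1/q\le|\xi|\le2q$. For a
local function $\psi$ put
\[
\psi^{(q)}=\int k_q(t)\,\psi\circ T^f_t\,dt .
\]
This function depends continuously on $f\in U$ in the uniform norm. For
fixed $f$, unique ergodicity gives $\psi^{(q)}\to\psi-\mu_f(\psi)$
uniformly as $q\to\infty$.

Our first lemma is a form of polynomial weak mixing. The proof is the
Erd\H{o}s--Kahane argument as used in \cite{BS2,Tr,ST}. We include it
because we need a bound on the exceptional set.

\begin{lem}\label{EK}
For each $q$ there are $\beta>0$ and sets $U_R\subset U$, increasing with
$R\ge1$, such that $|U\setminus U_R|\le CR^{-\beta}$ and the following
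holds. For every local $\psi$, every $f\in U_R$ and $x\in\T$, and every
measurable $h$ with $|h|\le1$,
\begin{equation}\label{wm}
\Av_{p\in B_R}\Bigl|\Av_{t\in B_R}h(t)\,\psi^{(q)}(T_{t+p}x)\Bigr|^2
\le C_\psi R^{-\beta}.
\end{equation}
\end{lem}

\begin{proof}
Let $\Lambda^*\subset V$ be the dual lattice. For $\alpha\in V$ write
$\alpha M^j=\nu_j+r_j$, with $\nu_j$ a nearest point of $\Lambda^*$. The
differences $\nu_{j+1}-\nu_jM$ lie in a finite subset of $\Lambda^*$.
There is a $\rho>0$ such that they vanish when $|r_j|,|r_{j+1}|<\rho$.
Call $\alpha$ \emph{$n$-exceptional} if $|r_j|\ge\rho$ for fewer than
$\kappa n$ of the indices $j\le n$. If $\kappa$ is small, counting the
sequences $(\nu_j)$ shows that the $n$-exceptional $\alpha$ in a bounded
set give at most $C\theta^{n/2}$ values of $\nu_n$. Each value determines
$\alpha|_{E^+}$ to within $C\theta^{-n}$.

Take $\alpha=\xi\cdot f$ with $\xi$ in the annulus. By flexibility there
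is a vector $w\in E^+$ outside $\iota(\R^d)$. Given $f\iota$ and $\nu_n$,
the equation $\alpha\iota=\xi\cdot f\iota$ determines $\xi$ to within
$C\theta^{-n}$. The equation $\alpha(w)=\xi\cdot f(w)$ then confines
$f(w)$ to a slab of width $C\theta^{-n}$. So the $f\in U$ for which some
$\xi\cdot f$ is $n$-exceptional form a set of measure at most
$C\theta^{-n/2}$. Let $U_R$ consist of the $f$ for which this happens for
no $n$ with $\lambda^{2n+2}\ge R$.

Fix $f\in U_R$ and $\xi$. For a supertile $Q$ of a tiling $x$ put
\[
I(Q)=\int_{F_x(Q)}e^{2\pi i\xi\cdot t}\psi(T_tx)\,dt .
\]
Let $\eta_j$ be the supremum of $|I(Q)|/|F_x(Q)|$ over all $x$ and all
supertiles of level $j$. It is nonincreasing in $j$. Choose finitely many
return classes that generate $\Lambda$. By repetitivity there is a $K$
such that, for each generator $v$ and each $j\ge K$, every supertile of
level $j+K$ contains two supertiles of level $j-K$ with the following
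property: they differ by a return of class $M^jv$, and their
surroundings agree to distance $\lambda^{j}R_0/2$. For large $j$ their
integrals differ by the factor $e^{2\pi i\alpha(M^jv)}$. If
$|r_j|\ge\rho$, this factor is bounded away from $1$ for some generator,
so $\eta_{j+K}\le(1-c)\eta_{j-K}$. Hence $\eta_{n+K}\le C_\psi e^{-cn}$
when $\alpha$ is not $n$-exceptional. Fill $B_{3R}$, up to a boundary
layer, with images of supertiles of diameter comparable to $\sqrt R$. For
small $\beta$ we get
\[
\Bigl|\int_{B_{3R}}e^{2\pi i\xi\cdot t}\psi(T_tx)\,dt\Bigr|
\le C_\psi R^{d-\beta}.
\]

Let $\Psi(t)=\psi(T_tx)1_{B_{3R}}(t)$. On $B_{2R}$ we have
$\psi^{(q)}(T_tx)=k_q*\Psi(t)+O(R^{-1})$. By Plancherel's theorem, the
correlation of $h1_{B_R}$ with $k_q*\Psi$ has $L^2$ norm at most
$CR^{d/2}\sup|\hat k_q\hat\Psi|\le C_\psi R^{3d/2-\beta}$. This gives
\eqref{wm}.
\end{proof}

For almost every $f$, then, \eqref{wm} holds for every $q$ and all large
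$R$. Taking $h$ to be a character shows that every $\psi^{(q)}$ is
orthogonal to every eigenfunction. So $\T_f$ is weakly mixing.

We now show that a nonzero defect produces independence. Put
$\ell_n=\theta^{n/3}$.

\begin{thm}\label{shear}
For almost every $f$, the following holds for $\mu$-almost every $y$, for
all $v\in\Lambda$ and all $c>0$. As $n\to\infty$ through the indices with
$|\Delta_v(\sigma^{-n}y)|\ge c$, the distribution of
\[
\bigl(T_ty,\ T_{t+f(M^nv)}y\bigr),\qquad t\ \text{uniform in }B_{\ell_n},
\]
converges weakly to $\mu_f\times\mu_f$.
\end{thm}

\begin{proof}
Fix $v$, $c$, $q$, $\epsilon>0$ and local functions $\phi,\psi$, with
$|\phi|\le1$. Put $v_n=M^nv$ and
\[
a_n(y,f)=\Av_{t\in B_{\ell_n}}\phi(T^f_ty)\,
\psi^{(q)}(T^f_{t+f(v_n)}y).
\]
We claim that for large $n$, uniformly in $y$ with
$|\Delta_v(\sigma^{-n}y)|\ge c$,
\begin{equation}\label{bad}
\bigl|\{f\in U:|a_n(y,f)|>\epsilon\}\bigr|\le C\ell_n^{-\beta}.
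\end{equation}
The right side is summable. By Fubini's theorem and the Borel--Cantelli
lemma, applied to countably many choices of the data, any limit $\nu$ of
the distributions satisfies $\nu(\phi\otimes\psi^{(q)})=0$. Letting
$q\to\infty$ gives $\nu=\mu_f\times\mu_f$. So it suffices to prove
\eqref{bad}.

Fix such a $y$, and a shape $f_*\in U_{\ell_n}$. Define $s$ by
$f_*\gamma_y(s)=f_*(v_n)$, and put
\[
y_*=y-s,\qquad w=\gamma_y(s)-v_n .
\]
Then $f_*(w)=0$. Also $w^+=H_y(s)-v_n^++O(1)$, and applying $f_0$ gives
$|s-f_0v_n|\le C|w|+C$. It follows that
$|\Delta_{v_n}(y)|\le C|w|+C$. Since
$\Delta_{v_n}(y)=M^n\Delta_v(\sigma^{-n}y)$, we get
$|w|\ge\theta^n/C$ for large $n$.

Let $r=\ell_n/|w|$, and consider $f=f_*+\delta\in U$ with
Hilbert--Schmidt norm $|\delta|\le r$. Since
$f\gamma_y(s)=f(v_n)+\delta(w)$, we have the exact identity
\[
T^f_{f(v_n)}y=T^f_{-\delta(w)}y_*,\qquad|\delta(w)|\le\ell_n .
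\]
For $|t|\le2\ell_n$ and any tiling $x$, the tilings $T^f_tx$ and
$T^{f_*}_tx$ differ by a translation of length
$O(r\ell_n)=O(\theta^{-n/3})$. Therefore, with $\psi^{(q)}$ now computed
for $f_*$,
\[
a_n(y,f)=\Av_{t\in B_{\ell_n}}\phi(T^{f_*}_ty)\,
\psi^{(q)}(T^{f_*}_{t-\delta(w)}y_*)+o(1),
\]
uniformly. If $\delta$ is uniform in the ball of radius $r$, then
$\delta(w)$ has density at most $C\ell_n^{-d}$ on $B_{\ell_n}$. By
\eqref{wm} and Chebyshev's inequality, the shapes with $|a_n|>\epsilon$
occupy a proportion at most $C\ell_n^{-\beta}$ of the ball of radius $r$
about $f_*$. Every point of $U_{\ell_n}$ is the center of such a ball. By
Vitali's covering lemma, $U_{\ell_n}$ is covered by a family of them with
bounded total volume. Since
$|U\setminus U_{\ell_n}|\le C\ell_n^{-\beta}$, this proves \eqref{bad}.
\end{proof}

We need one more generic property. If $0\ne w\in\Lambda$ then
$w^+\neq0$, since otherwise the nonzero lattice vectors $M^nw$ would tend
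to $0$. So $\{f\in U:|f(M^nw)|\le n\}$ has measure $O(n\theta^{-n})$, and
for almost every $f$,
\begin{equation}\label{grow}
|f(M^nw)|\to\infty\qquad\text{for all }0\ne w\in\Lambda .
\end{equation}
Call $f$ \emph{typical} if it lies in the interior of $U$ and satisfies
\eqref{grow}, the conclusion of Theorem \ref{shear}, and \eqref{wm} for
every $q$ and all large $R$.

\section{Self-Joinings}

Fix a typical $f$. Let $L_1$ and $C_1$ be large constants, to be chosen
in Lemma \ref{track}. Let $\Sigma\subset\Lambda$ be the finite set of
classes of returns of length at most $L_1$. A pair $(x,y)$ is
\emph{broken at level $n$} if there are $|t|\le C_1\lambda^n$ and
$v\in\Sigma$ such that
\[
\sigma^{-n}T_tx\text{ has a return of size }R_0+2\text{ and class }v,
\qquad\Delta_v(\sigma^{-n}T_ty)\ne0 .
\]
Apply Lemma \ref{gap} with a small $r$. We obtain constants $c_2,C_2$
such that, for a broken pair, there is a ball $B$ of radius
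$c_2\lambda^n$ with the following properties, where $t_B=f(M^nv)$. Both
$B$ and $B+t_B$ lie in $B_{C_2\lambda^n}$, and for all $p\in B$,
\begin{equation}\label{ball}
T_{p+t_B}x\text{ agrees with }T_px\text{ on }B_{\lambda^n},\qquad
|\Delta_v(\sigma^{-n}T_py)|\ge c_2 .
\end{equation}

\begin{lem}\label{bessel}
Let $J\ne\mu_f\times\mu_f$ be an ergodic self-joining of $\T_f$. Then
$J$-almost every pair is broken at only finitely many levels.
\end{lem}

\begin{proof}
Suppose that the pairs broken at infinitely many levels have measure
$2c_0>0$. Since $J$ is not the product, there are a local function $\phi$
and a function $\psi$ of the form $\psi_0^{(q)}$, with $\psi_0$ local,
such that
\[
|\phi|,|\psi|\le1,\qquad\textstyle\int\phi(x)\psi(y)\,dJ=\kappa>0 .
\]
Put $c_3=5^{-d}c_0(c_2/C_2)^d$. Fix an integer $K>4/(c_3\kappa)^2$ and a
small $\epsilon>0$.

We use integers $N_1<N_1'<\dots<N_K<N_K'$, chosen in this order. Each
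$N_k$ is large in terms of the earlier choices, as specified below. Each
$N_k'$ is so large that the pairs broken at some level in $[N_k,N_k']$
have measure greater than $c_0$. We then take a pair $z=(x,y)$ that
satisfies the ergodic theorem for the finitely many functions that occur.
Densities and means on $\R^d$ are taken along $B_R$, $R\to\infty$.

For each $k$, the set of $p$ such that $(T_px,T_py)$ is broken at a level
$n\in[N_k,N_k']$ has density greater than $c_0$. By Vitali's lemma we can
select disjoint balls $p+B_{C_2\lambda^n}$ whose union has lower density
at least $5^{-d}c_0$. Each contains balls $B$ and $B+t_B$ satisfying
\eqref{ball}. Let $\mathcal B_k$ be the family of these $B$. Its members
are disjoint, as are their translates $B+t_B$, and each of the two
families has lower density at least $c_3$. Define
\[
\Phi(p)=\phi(T_px),\qquad
\Psi_k(p)=\begin{cases}\psi(T_{p+t_B}y),&p\in B\in\mathcal B_k,\\
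0,&\text{otherwise.}\end{cases}
\]

\emph{Each $\Psi_k$ is correlated with $\Phi$.} If $N_1$ is large, then
\eqref{ball} gives
\[
\int_B\Phi\Psi_k=\int_{B+t_B}\phi(T_px)\psi(T_py)\,dp .
\]
Choose $\ell$ so that the ergodic average of $\phi\otimes\psi$ over
$B_\ell$ is within $\epsilon$ of $\kappa$ in $L^1(J)$. If
$\lambda^{N_1}\gg\ell$, replacing the integrand by this average costs at
most $\epsilon|B|$. The balls $B+t_B$ are disjoint, so the lower mean of
$\Phi\Psi_k$ is at least $c_3\kappa-2\epsilon$.

\emph{The $\Psi_k$ are nearly orthogonal.} Define continuous functions
\[
G_l(y,y')=\sum_{n=N_l}^{N_l'}\ \sum_{v\in\Sigma}
\Bigl|\Av_{t\in B_{\ell_n}}\psi(T_{t+f(M^nv)}y)\,\psi(T_ty')\Bigr| .
\]
Integrating \eqref{wm} over $y'$ gives
$\int G_l\,d(\mu_f\times\mu_f)\le C\sum_{n\ge N_1}\ell_n^{-\beta/2}$,
which is less than $\epsilon$ if $N_1$ is large.

Let $l<k$, and let $B'\in\mathcal B_k$ have level $n'$. The members of
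$\mathcal B_l$ that cross $\partial B'$ have total volume at most
$\epsilon|B'|$ if $N_k$ is large. On a member $B\subset B'$ of level $n$,
replace $\Psi_l\Psi_k$ by its average over translates by $B_{\ell_n}$.
This costs at most $\epsilon|B|$, since $\ell_n=o(\lambda^n)$. Summing
over $B$,
\[
\Bigl|\int_{B'}\Psi_l\Psi_k\Bigr|\le2\epsilon|B'|
+\int_{B'}G_l(T_py,T_{p+t_{B'}}y)\,dp .
\]
If $N_k$ is large, we may replace the last integrand by its average over
translates by $B_{\ell_{n'}}$ at a cost of $\epsilon|B'|$. By
\eqref{ball} and Theorem \ref{shear}, that average is at most $2\epsilon$
unless $T_py$ lies in an exceptional set. This set serves for all
$n'\ge N_k$ and all classes in $\Sigma$, and its measure tends to $0$ as
$N_k\to\infty$. Make the measure less than $\epsilon/(1+\sup G_l)$. Then
the mean of $\Psi_l\Psi_k$ over $B_R$ has absolute value at most
$7\epsilon$ for large $R$.

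Applying the Cauchy--Schwarz inequality to $\Phi$ and $\sum_k\Psi_k$ now
gives
\[
K(c_3\kappa-2\epsilon)\le(K+7K^2\epsilon)^{1/2},
\]
which is false for small $\epsilon$.
\end{proof}

Given a pair $(x,y)$, put $\zeta(r,s)=H_x(r)-H_y(s)$. Call $(r,s)$
\emph{matched} if $F_x(r)=F_y(s)$. The orbit of $(x,y)$ under the
diagonal action consists of the pairs $(x-r,y-s)$ with $(r,s)$ matched.
For all $r$ and $s$, Lemma \ref{H} gives
\begin{equation}\label{zeta}
F_x(r)-F_y(s)=f(\zeta(r,s))+O(1),\qquad f_0\zeta(r,s)=r-s .
\end{equation}

\begin{lem}\label{track}
For suitable $L_1$ and $C_1$ the following holds. If $(x,y)$ is broken at
only finitely many levels, then $\zeta$ is bounded on the set of matched
pairs, and $x$ is parallel to $y$.
\end{lem}

\begin{proof}
Take $k$ large, so that $(x,y)$ is broken at no level $n\ge k$. Let
$(r_*,s_*)$ be matched, and take $m\ge k$ with $\lambda^m\ge|r_*|$. We
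travel from the origin to $r_*$ in steps of increasing length.

Put $R_1=R_0+3$ and $r_{k-1}=0$. By repetitivity, choose $r_k,\dots,r_m$
with $|r_n-r_{n-1}|\le LR_1\lambda^n$ such that $\sigma^{-n}(x-r_n)$
agrees with $\sigma^{-n}(x-r_*)$ on $B_{R_1}$. Put $r_{m+1}=r_*$. For
$k\le n\le m$ the vector
\[
u_n=\lambda^{-n}(r_{n+1}-r_n)
\]
is a return of $\sigma^{-n}(x-r_n)$ of size $R_1$. Its length is bounded
in terms of $L$, $R_1$ and $\lambda$; let $L_1$ be that bound. Let $s_k$
be matched with $r_k$, and put $s_{n+1}=s_n+\lambda^nu_n$. Then
$|F_y(s_n)|\le C_1\lambda^n$ for a constant $C_1$ that does not depend on
$k$, $m$ or the pair. This fixes $C_1$.

We claim that $\zeta(r_n,s_n)=\zeta(r_k,s_k)$ for $k\le n\le m+1$. Assume
this for some $n\le m$. By \eqref{zeta}, $F_x(r_n)-F_y(s_n)=O(1)$, with a
constant independent of $k$ and $n$. Put $t=F_y(s_n)$. Then
$T_ty=y-s_n$, and $T_tx=x-r$ with $|r-r_n|=O(1)$, which is at most
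$\lambda^n$ because $k$ is large. So $u_n$ is a return of
$\sigma^{-n}T_tx$ of size $R_0+2$, with some class $v\in\Sigma$. The pair
is not broken at level $n$, so $\Delta_v(\sigma^{-n}(y-s_n))=0$. Hence
\[
H_{y-s_n}(\lambda^nu_n)=M^nv^+=H_{x-r_n}(\lambda^nu_n),
\]
which is the claim for $n+1$.

At the end, \eqref{zeta} gives $F_y(s_{m+1})=F_x(r_*)+O(1)$, so
$s_{m+1}=s_*+O(1)$. Thus $\zeta(r_*,s_*)=\zeta(r_k,s_k)+O(1)=O(\lambda^k)$,
uniformly in $(r_*,s_*)$. By \eqref{zeta}, $r_*-s_*$ is bounded too.
Therefore $H_x-H_y$ is bounded.
\end{proof}

\begin{lem}\label{fibers}
There is an $N$ with the following property. If $\zeta$ is bounded on the
matched pairs of $(x,y)$, then for each $x'$ the orbit closure of $(x,y)$
contains at most $N$ pairs $(x',y')$.
\end{lem}

\begin{proof}
Choose finitely many tilings $w_i$ such that every tiling, after a
translation of length less than $1$, agrees with some $w_i$ on
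$B_{R_0+2}$. Call $a$ an \emph{$n$-anchor of type $i$} of $x'$ if
$|a|<\lambda^n$ and $\sigma^{-n}(x'-a)$ agrees with $w_i$ on $B_{R_0+2}$.
For a pair $(x',y')$ with $n$-anchors $a$ and $b$, of types $i$ and $j$,
call $F_{y'}(b)-F_{x'}(a)$ the \emph{offset}.

Compare two pairs in the orbit of $(x,y)$, with anchors of the same types
$(i,j)$. The two anchors in $x$ differ by a return of class $M^nv_1$, and
those in $y$ by a return of class $M^nv_2$, where $v_1$ and $v_2$ are
return classes. The offsets differ by $f(M^n(v_2-v_1))$. By Lemma
\ref{H}, $(v_2-v_1)^-$ is bounded. The vector $M^n(v_1-v_2)^+$ is the
difference of two values of $\zeta$ at matched pairs, plus four terms of
the form $\pm H_{x'}(a)$. Since
$M^{-n}H_{x'}(a)=H_{\sigma^{-n}x'}(\lambda^{-n}a)$, the vector
$(v_1-v_2)^+$ is bounded for large $n$ by a constant independent of
$(x,y)$. As $\Lambda$ is discrete, each $(i,j)$ allows a bounded number
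of offsets. The same finite sets of offsets serve for the orbit closure,
because close tilings agree on a large ball after a small translation.

Now fix $x'$ and one of its $n$-anchors. Among sufficiently many partners
of $x'$, two, say $y_1$ and $y_2$, have anchors $b_1,b_2$ with the same
type and offset. Then $F_{y_1-b_1}(-b_1)=F_{y_2-b_2}(-b_2)$. These two
injective maps coincide on $B_{\lambda^n}$, so $b_1=b_2$, and $y_1$
agrees with $y_2$ on $B_{\lambda^n}$. The same two partners occur for
infinitely many $n$, so they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Weak mixing was shown in Section 3. The support of an ergodic joining is
the orbit closure of almost every pair. If the joining is not the
product, Lemmas \ref{bessel} and \ref{track} show that $\zeta$ is bounded
along the orbit of such a pair. By continuity it is bounded along every
orbit in the closure, so the support consists of parallel pairs. Lemma
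\ref{fibers}, applied to each coordinate, bounds the fibers.
\end{proof}

To count the joinings we count parallel tilings.

\begin{lem}\label{orbits}
If there is no straight direction, then there is an $N$ such that any set
of mutually parallel tilings lies in at most $N$ orbits.
\end{lem}

\begin{proof}
Let $\epsilon=1/(L(R_0+\lambda))$. By compactness there is an $N$ such
that, among any $N+1$ tilings, two agree on $B_{R_0+1}$ after a
translation of length at most $\epsilon$. Take $N+1$ parallel tilings and
apply this to their images under $\sigma^{-n}$. We get two of them, $y$
and $y'$, such that for infinitely many $n$ the tiling $y'$ agrees with
$y-e_n$ on $B_{(R_0+1)\lambda^n}$, where $|e_n|\le\epsilon\lambda^n$. If
$e_n$ has a bounded subsequence, then $y'$ is a translate of $y$, as
required.

Suppose instead that $|e_n|\to\infty$. For $|s|\le\lambda^n$,
\[
H_{y-s}(e_n)-H_y(e_n)=H_{y-e_n}(s)-H_y(s)=H_{y'}(s)-H_y(s),
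\]
which is bounded. Rescale by $\sigma^{-j}$, where
$\lambda^j\le|e_n|<\lambda^{j+1}$, and pass to a limit. Since $M^{-j}$
contracts $E^+$, we obtain a tiling $w$ and a vector $e$, with
$1\le|e|\le\lambda$, such that $H_{w-s}(e)$ is constant for
$|s|\le1/\epsilon$. Every tiling agrees with one of these $w-s$ on
$B_{R_0+\lambda}$. So $H_x(e)$ is independent of $x$, and $e$ is a
straight direction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
(1) Let $J_0,\dots,J_N$ be ergodic self-joinings other than the product.
Couple them over the first coordinate and take an ergodic component. We
obtain a random tuple $(x,y_0,\dots,y_N)$ of parallel tilings in which
$(x,y_i)$ has law $J_i$. By Lemma \ref{orbits}, $y_j=T_ty_i$ for some
$i\ne j$ and some $t$. By ergodicity we may take $i$, $j$ and $t$
constant. So $J_j=(\mathrm{id}\times T_t)J_i$.

(2) The graph of an element of the centralizer is an ergodic
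self-joining, so this follows from (1).

(3) Let $J=\int J_\omega\,d\omega$ be an ergodic joining with $Y$ that is
not the product, disintegrated over $Y$. The self-joining
$\int J_\omega\times J_\omega\,d\omega$ is not the product either, so it
gives positive mass to the parallel pairs. By Lemma \ref{orbits}, the
$J_\omega$-mass of the orbit of $x$ is positive for a set of $(x,\omega)$
of positive measure. This mass is an invariant function, hence constant.
So $J_\omega$ is carried by finitely many orbits. On each of them it is a
finite measure on a copy of $\R^d$, and its coordinatewise least median
marks a point equivariantly. The displacement from the marked point to
$x$ is invariant, hence constant. So $J_\omega$ has a single atom on each
of these orbits and no other mass.
\end{proof}

\section{Measurable Conjugacies}

Let $f$ be typical, and assume that there is no straight direction. The
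centralizer of $\T_f$ is a Polish group in the weak topology. By Theorem
\ref{B}(2) it is covered by countably many translates of the compact set
$\{T_t:|t|\le1/2\}$. By Baire's theorem, $\{T_t:|t|\le1\}$ is a
neighborhood of the identity. So there are finitely many local functions
$\psi_i$ and an $\epsilon_1>0$ such that, with
$D(y,y')=\sum_i|\psi_i(y)-\psi_i(y')|$,
\begin{equation}\label{nonrigid}
\int D(T_ey,y)\,d\mu_f(y)<\epsilon_1\quad\Longrightarrow\quad|e|\le1 .
\end{equation}

Primes will refer to the second tiling space $\T'$. Fix $w'\in\T'$. A
\emph{visit} in $x\in\T'$ is a point $r$ such that $x-r$ agrees with $w'$
on $B_{R_0'+1}$. The class of a pair of visits is the class of the return
between them.

\begin{lem}\label{span}
For each $N$ there is a $K$ with the following property. For any
$x\in\T'$ and any coloring of its visits in $B_K$ with $N$ colors, the
classes of the equally colored pairs span $E'$.
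\end{lem}

\begin{proof}
Suppose not. Every patch of $w'$ occurs in all large balls. So there are
unit vectors $\alpha_j\in V'$ such that $\alpha_j\circ\gamma'_{w'}$ takes
at most $N$ values on the visits of $w'$ in $B_j$. A limit $\alpha\ne0$
has this property for all visits of $w'$. For a return class $v$ and
large $n$, the vector $M'^nv$ is the class of a pair of visits of $w'$.
So $\alpha M'^n$ takes only finitely many values as $n$ varies. Then $M'$
has a root of unity as an eigenvalue, contrary to hyperbolicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $\pi:\T'_g\to\T_f$ be a measurable factor map. Take a typical
$x\in\T'$, and put $y=\pi(x)$. Let $m=m_n$ be the least integer with
$\lambda^m\ge\lambda'^n$. Call $p\in\R^d$ an \emph{$n$-visit} if the
origin is a visit in $\sigma'^{-n}T'_px$. Two $n$-visits satisfy
$p'-p=g(M'^nv')$ for a return class $v'\in\Lambda'$.

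For a small constant $c_0$ and all $|t|\le c_0\lambda'^n$, the tilings
$T'_{p+t}x$ and $T'_{p'+t}x$ agree on $B_{\lambda'^n}$. Approximate the
functions $\psi_i\circ\pi$ in $L^1$ by local functions, and apply the
ergodic theorem to the errors. For each fixed $K_1$ we get
\begin{equation}\label{close}
\Av_{|t|\le c_0\lambda'^n}D(T_{p+t}y,T_{p'+t}y)\longrightarrow0,
\end{equation}
uniformly over the $n$-visits $p,p'\in B_{K_1\lambda'^n}$.

Let $\epsilon_0$ be small. Cover $\T$ by $N$ sets such that any two
tilings in the same set agree on $B_{R_0+2}$ after a translation of
length at most $\epsilon_0$. Color each $n$-visit $p$ by a set containing
$\sigma^{-m}T_py$. If $p$ and $p'$ have the same color, there is an $e$
with $|e|\le C\epsilon_0\lambda^m$ such that $\sigma^{-m}T_{p+e}y$ and
$\sigma^{-m}T_{p'}y$ agree on $B_{R_0+2}$. Hence
\[
p'-p-e=f(M^mw)
\]
for a return class $w\in\Lambda$. Also, if $c_0$ was chosen small enough,
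we may replace $p'$ by $p+e$ in \eqref{close}.

The nonnegative function $D(T_e\,\cdot\,,\cdot)$ is local, of radius
$O(|e|+1)$. Its average over some orbit ball of radius $|e|+1$ is at
least its integral. By linear repetitivity, the patch that determines it
on that ball recurs in every ball of radius $C(|e|+1)$. So its average
over any larger ball is at least a fixed multiple of its integral. If
$\epsilon_0$ is small in terms of $c_0$, this applies to the ball in
\eqref{close}. By \eqref{nonrigid}, $|e|\le1$ for large $n$.

Now choose $K_1$ by Lemma \ref{span}. For every large $n$ we obtain a
basis $v_i'\in\Lambda'$ of $E'$ and vectors $w_i\in\Lambda$, all bounded
independently of $n$, with $|g(M'^nv_i')-f(M^{m_n}w_i)|\le1$. Define
$A_n:E'\to E$ by $A_nv_i'=w_i$. The maps $A_n$ lie in a finite set
$\mathcal A$ of rational maps, and
\begin{equation}\label{approx}
\|gM'^n-fM^{m_n}A_n\|\le C .
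\end{equation}
Comparing $n$ with $n+1$, we see that
\[
fM^{m_n}\bigl(A_nM'-M^{m_{n+1}-m_n}A_{n+1}\bigr)
\]
is bounded. The bracket takes finitely many rational values, so by
\eqref{grow} it vanishes for large $n$. That is,
$A=M^{m_n}A_nM'^{-n}$ is eventually independent of $n$. By
\eqref{approx}, $(g-fA)M'^n$ is bounded. So $g-fA$ vanishes on $E'^+$,
and is asymptotically negligible. Two distant indices with the same $A_n$
give $M^aA=AM'^b$ with $a,b\ge1$.

Since $fA\iota'=g\iota'$ is invertible, the image of $A\iota'$ contains a
vector $v\ne0$, and $M^av=\lambda'^bv$. The spectral radius of $M$ is
$\lambda$, because $\gamma$ is Lipschitz and so $|M^nw|\le C\lambda^n$
for each return class $w$. Thus $\lambda'^b\le\lambda^a$. On the other
hand, $\lambda'^nM^{-m_n}A\iota'=A_n\iota'$ is bounded, so
$|M^{-m_n}v|\le C\lambda^{-m_n}$. This gives $\lambda'^b\ge\lambda^a$.
Taking for $A^*$ the transpose of $A$ proves (1).

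For (2), take $\T'=\T$, $V'=V$ and $g\in U$, so that $m_n=n$. The
constants $c_0,\epsilon_0,N,K_1$, and hence the set $\mathcal A$, can be
chosen independently of $g$ and $\pi$. The sequence $M^{-n}AM^n$
eventually lies in $\mathcal A$. Conjugation by $M$ is injective, so the
sequence is periodic and $A\in\mathcal A$. Thus $g|_{E^+}$ is one of the
finitely many maps $fA|_{E^+}$ with $A\in\mathcal A$. If $g$ is close
enough to $f$, this forces $g=f$ on $E^+$. In that case $\T_f$ and $\T_g$
are topologically conjugate by \cite[Theorem 2.2]{CS}. A topological
conjugacy is a measurable isomorphism by unique ergodicity.
\end{proof}

\section{Straight Directions and Examples}

\begin{lem}\label{auto}
Let $V$ be flexible. If $d=1$, or if $\lambda$ is not a Pisot number,
then there is no straight direction.
\end{lem}

\begin{proof}
Let $e$ be straight. Then $H_x(te)-t\iota e$ is bounded, so by
self-similarity it vanishes for all $x$ and $t$. If $d=1$, this puts
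$v^+$ in $\iota(\R)$ for every return class $v$, contrary to flexibility.

Suppose that $\lambda$ is not Pisot. Let $E_1$ be the smallest rational
subspace of $E$ that contains $\iota e$. It is $M$-invariant, so every
algebraic conjugate of $\lambda$ is an eigenvalue on it. By
hyperbolicity, some conjugate other than $\lambda$ has modulus greater
than one. Hence there is a nonzero $w\in E_1\cap E^+$ with $f_0w=0$.

Let $0\le\tau\le1$. By Kronecker's theorem there are $t_j\in\R$ and
$v_j\in\Lambda$ with $t_j\iota e-v_j\to\tau w$. Fix $x$, and write
$t_je=u_j+s_j$, where $u_j$ is a return of $x$ with class $v_j'$ and
$|s_j|\le LR_0$. Then
\[
\tau w=\lim_j\bigl((v_j'-v_j)^++H_{x-u_j}(s_j)\bigr).
\]
For large $j$ both components of $v_j'-v_j$ are bounded independently of
$\tau$. By finite local complexity, the functions $H_{x-u_j}$ have only
finitely many restrictions to $B_{LR_0}$. So $\tau w=v^++h(s)$, with
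$(v,h)$ in a fixed finite set. Applying $f_0$ gives $s=-f_0v$. This
leaves only finitely many values of $\tau$, a contradiction.
\end{proof}

As an example, take $K\ge10$ and the substitution
\[
a\mapsto a^Kb,\qquad b\mapsto ab^K
\]
on unit intervals. Let $V$ be spanned by the two classes that count
letters. The eigenvalues are $K+1$ and $K-1$, and a shape assigns a
length to each letter. One component $h$ of $H$ increases by $1$ across
each $a$ and decreases by $1$ across each $b$. Summing over the levels of
subdivision, we find that on each tile $h$ differs from its linear
interpolant by at most
\[
\frac{2K}{K^2-1}\sum_{j\ge0}(K-1)^{-j}=\frac{2K}{(K+1)(K-2)}<\frac14 .
\]
If $x$ and $y$ are parallel, then the functions $h$ of $\sigma^{-n}x$ and
$\sigma^{-n}y$ are uniformly close for large $n$. Tiles of these two
tilings that overlap in length at least $1/2$ must then carry the same
letter, since otherwise the increments of the interpolants over the
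overlap would differ by at least $1$. So $y$ is a translate of $x$. By
Theorem \ref{A}, almost every pair of lengths gives a flow with two-fold
minimal self-joinings.

The same conclusion holds for the product of $d$ copies of this tiling,
with $V$ spanned by the $2d$ counting classes. Indeed, parallel product
tilings have parallel coordinates. The undeformed product has $d$ obvious
factors. Yet almost every choice of its $2d$ edge vectors gives an
$\R^d$-action with two-fold minimal self-joinings, and so with no
measurable symmetries other than translations.

The hypothesis on straight directions cannot be dropped from Theorem
\ref{B}. Multiply the first example by the pure point substitution
$a\mapsto a^Kb$, $b\mapsto a^{K+1}$, adding to $V$ only the length class
of the new factor. The uncountably many measurable symmetries of that
factor commute with every deformed action. Nor can ``almost every'' be
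replaced by ``every'' in Theorem \ref{A}, since a shape with integer edge
vectors has a torus factor.

Several questions remain open here. We have treated only two-fold
joinings. Theorem \ref{C} recovers the shape from an isomorphism, but
does not assert that the isomorphism is itself continuous. Finally,
eigenvalues of modulus one must be left out of $V$, so our results say
nothing about deformations of the Penrose tiling along the eigenvalue
$-1$ discussed in \cite{CS}.

\end{document}
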